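# Reachability Labels in Directed Graphs with Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** A fault-tolerant labeling scheme for single-source reachability gives a short label to each vertex and edge of a directed graph with source $s$. From the labels of a vertex $u$ and of at most $f$ failed edges, and nothing else, one must decide whether $s$ still reaches $u$. Polylogarithmic labels were known for $f\le2$ [Choudhary, ICALP '16]. We show that for every fixed $f\ge2$, the optimal label length with bounded error is
$$\Theta\big(\log^f n/(\log\log n)^{f-2}\big).$$
One more factor of $\log n$ gives labels that are correct on every query. The upper bound combines flow augmentation [Kim et al., STOC '22] with representative sets, as Banik et al. did for cuts with matroid constraints. The lower bound is unconditional and holds on acyclic graphs. Thus the exponent of the logarithm must grow with $f$, which does not happen in undirected graphs. As an application, we obtain polylogarithmic labels for strong connectivity. All results also hold for vertex failures.

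## 1 Introduction

Deciding what remains connected after a few failures is a basic task in the study of networks. Courcelle and Twigg [10] introduced a local form of this task, in which the answer must be computed from short labels attached to the queried vertices and the failed elements. For undirected graphs, such labels are now well understood. Dory and Parter [11] handled $f$ edge failures, and Long, Pettie and Saranurak [16] recently gave deterministic labels of $O(\log^2n)$ bits, whatever the value of $f$. For vertex failures, $\mathrm{poly}(f,\log n)$ bits suffice [17].

In directed graphs, reachability between arbitrary pairs needs labels of $\Omega(n)$ bits even without failures, since it can encode any bipartite graph. The natural problem therefore has a fixed source.

> **Fault-Tolerant Reachability Labeling**
>
> **Input:** A directed graph $G$ on $n$ vertices, a source $s$, and an integer $f$.
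>
> **Task:** Label the vertices and edges so that, for every vertex $u$ and every set $F$ of at most $f$ edges, the labels of $u$ and $F$ determine whether $s$ reaches $u$ in $G-F$.

For $f=1$ this is an ancestor test in a dominator tree, and $O(\log n)$ bits suffice. For $f=2$, Choudhary [7] gave labels of $O(\log^3n)$ bits. For larger $f$, one can write the $O(2^fn)$-edge subgraph of Baswana, Choudhary and Roditty [5] into every label. To our knowledge, no polylogarithmic bound was known for any $f\ge3$.

More is known about centralized oracles, where a query may inspect any part of a global data structure. Van den Brand and Saranurak [6] handle many failures in near-quadratic space, and Ahi et al. [1] treat a fixed pair of vertices. Closest to our work in method, Anand, Saranurak and Wang [2] developed a rooted form of flow augmentation. For constant $f$, it lets them test whether $G-F$ is strongly connected with $n^{1+o(1)}$ space and $n^{o(1)}$ query time. A labeling scheme faces a further difficulty: everything a query needs must have been placed on one of its $f+1$ elements in advance.

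### 1.1 Our Results and Methods

We study the following question.

> **Question 1.** Do directed graphs admit polylogarithmic reachability labels for every fixed number of failures? If so, can the exponent be independent of $f$, as it is in undirected graphs?

The answers are yes and no, respectively. Throughout, let
$$\lambda_f(n)=\frac{\log^fn}{(\log\log n)^{f-2}}.$$

**Theorem 1.** *For every fixed $f\ge2$, the optimal label length for single-source reachability under $f$ failures, with error probability at most $1/3$ per query, is $\Theta(\lambda_f(n))$. This holds for edge failures and for vertex failures.*

Table 1 lists all our results. The bound is tight for bounded error. For labels that never err, a gap of $\log n$ remains.

| Query | Error | Upper bound | Lower bound |
|---|---|---|---|
| Single-source reachability | $1/3$ | $O(\lambda_f(n))$ | $\Omega(\lambda_f(n))$ |
| Single-source reachability | none | $O(\lambda_f(n)\log n)$ | $\Omega(\lambda_f(n))$ |
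| Strong connectivity of two vertices | none | $O(\lambda_f(n)\log^2n)$ | $\Omega(\lambda_f(n))$ |

*Table 1: Label length in bits, for fixed $f\ge2$.*

A first approach to Question 1 is to look for a few spanning trees such that, whenever $u$ is reachable, one of its tree paths survives. This fails already for $f=2$. Take two paths $a_1\dots a_n$ and $b_1\dots b_n$, add all edges $a_ib_i$, and let $s=a_1$. Deleting $a_ia_{i+1}$ and $b_{i-1}b_i$ leaves exactly one path to $b_n$, and this path is different for each $i$.

We start instead from the idea that Banik, Fomin, Golovach, Inamdar, Jana and Saurabh [4] used for cuts with matroid constraints. Flow augmentation [15] turns an unknown minimal cut into a minimum cut. The cut then amounts to one position on each flow path, and the remaining information can be compressed into a representative family. This suggests storing in each edge its position on a flow path. However, the paths depend on the target $u$, and an edge cannot store a position for each of $n$ targets.

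**Sharing the flow paths.** We let many targets use the flow paths of a common *hub*, in the spirit of 2-hop labels [9]. Let $F$ be a minimal $(s,u)$-cut. A vertex can serve as a hub if it reaches $u$ in $G-F$ and $F$ is a minimal cut for it too. Our main structural result (Lemma 9) says that every minimal hitting set for the possible hub sets of $u$ has size bounded in terms of $f$. It follows that each hub needs positions only within a small region. The part of the flow paths outside this region is replaced by a representative set. Each representative is cut off by a proper subset of $F$, so it can be tested recursively. Each level of this recursion costs about one logarithmic factor.

**The lower bound.** This cost is unavoidable. We construct acyclic graphs in which each additional failure selects one of about $\log n/\log\log n$ scales. Every combination of scales exposes fresh information that the failed vertices have no room to store.

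## 2 Preliminaries

**Notations.** We write $[k]=\{1,\dots,k\}$, and logarithms are binary. Graphs are directed and simple. We fix $f\ge2$, and $O_f$ and $\Omega_f$ hide factors that depend only on $f$. By adding isolated vertices, we may assume that $n$ is large.

A vertex is *alive under* $F\subseteq E(G)$ if $s$ reaches it in $G-F$, and *dead under* $F$ otherwise. If $u$ is dead under $F$, then $F$ is an *$(s,u)$-cut*. A *$k$-cut* is a pair $(u,F)$ in which $F$ is an inclusion-minimal $(s,u)$-cut of size $k\ge1$. Its *cone* and *tight cone* are
$$X(u,F)=\{v: v\text{ reaches }u\text{ in }G-F\},$$
$$Y(u,F)=\{v\in X(u,F): F\text{ is a minimal }(s,v)\text{-cut}\}.$$

**Observation 2.** *Let $(u,F)$ be a $k$-cut with cone $X$ and tight cone $Y$.*

1. *All vertices of $X$ are dead under $F$. The edges entering $X$ are exactly those of $F$, and their tails are alive under $F$.*
2. *A vertex $v\in X$ lies in $Y$ if and only if the head of every edge of $F$ reaches $v$ in $G-F$. Every vertex of $X\setminus Y$ is dead under $F\setminus\{e\}$ for some $e\in F$.*
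3. *We have $u\in Y$, and $Y(h,F)\subseteq Y$ for every $h\in Y$.*

*Proof.* Let $v$ be dead under $F$ and let $e\in F$. Then $v$ is alive under $F\setminus\{e\}$ exactly when, in $G-F$, the source reaches the tail of $e$ and the head of $e$ reaches $v$. All three items follow from this and the definitions. ∎

**Labeling schemes.** A scheme consists of a possibly randomized encoder and a decoder. The decoder knows $n$ and $f$, and sees only the labels of the elements of the query. We pad all labels to a common length. The scheme has *error* $\varepsilon$ if, for every graph and every query, the answer is wrong with probability at most $\varepsilon$. It is *exact* if $\varepsilon=0$.

Splitting each vertex $v$ into an edge $v_{\rm in}v_{\rm out}$ turns a vertex failure into an edge failure and doubles $n$. Hence it suffices to prove upper bounds for edge failures and lower bounds for vertex failures.

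**Representative sets.** We use the anti-isolation lemma [18] with the bound that Hoppenworth, Saranurak and Wang obtained from the ideas of [5].

**Proposition 3 ([13]).** *Let $r,t_1,\dots,t_N$ be vertices of a directed graph $G$, and let $F_1,\dots,F_N$ be sets of at most $f$ edges. Suppose that $r$ reaches $t_j$ in $G-F_i$ if and only if $i=j$. Then $N\le2^f$.*

A subset $W'$ of a vertex set $W$ *represents* $W$ if, whenever $|F|\le f$ and some vertex of $W$ is alive under $F$, some vertex of $W'$ is alive under $F$. Suppose $W'$ is minimal with this property. Then each of its vertices is the only alive one under some $F$, so $|W'|\le2^f$ by Proposition 3.

**Flow augmentation.** The following is Theorem 3.1 of Kim, Kratsch, Pilipczuk and Wahlström, restricted to minimal cuts. In $G+A$, the edges of $G$ have capacity one and the added arcs $A$ have infinite capacity.

**Proposition 4 ([15]).** *A randomized polynomial-time algorithm, given $G,s,t,k$, outputs a set $A\subseteq V(G)\times V(G)$ and a maximum $(s,t)$-flow in $G+A$, given as a collection of paths. For every minimal $(s,t)$-cut $F$ of size $k$, both of the following hold with probability $2^{-O(k^4\log k)}$:*

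- *$s$ reaches the same vertices in $(G+A)-F$ as in $G-F$;*
- *the flow consists of $k$ paths, each containing exactly one edge of $F$.*

## 3 Structure of Minimal Cuts

In this section we first extract from Proposition 4 a statement about $G$ alone. We then use it to study the tight cones of a fixed vertex. Throughout, $2\le k\le f$.

### 3.1 Arranging a cut along chains via flow augmentation

**Definition 5 (Chain system).** A *chain system* is a tuple $(C_1,\dots,C_k)$ of pairwise disjoint sequences of distinct edges of $G$. The sequences need not be paths. The system *fits* a $k$-cut $(u,F)$ if, for every $p\in[k]$:

- $C_p$ contains exactly one edge of $F$;
- both ends of every earlier edge of $C_p$ are alive under $F$;
- both ends of every later edge of $C_p$ lie in $X(u,F)$.

The next observation is immediate from the definition and Observation 2.

**Observation 6.** *Suppose the system fits $(u,F)$, and the edge of $F$ in $C_p$ has position $x$. An edge of $C_p$ with a dead head has position at least $x$, and one with a dead tail has position greater than $x$. The system still fits after deleting any edges outside $F$ from the chains.*

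**Lemma 7.** *There is $\rho=2^{-O(f^4\log f)}$ and a randomized polynomial-time algorithm that, given $u$ and $k$, outputs a chain system fitting each $k$-cut $(u,F)$ with probability at least $\rho$.*

*Proof.* Apply Proposition 4 to $(G,s,u)$ to get paths $P_1,\dots,P_k$. Independently, apply it to the reverse of $G$, with source $u$ and sink $s$. Reverse the resulting paths and number them $P'_1,\dots,P'_k$ in random order. If either flow does not have $k$ paths, output empty chains.

Call an edge of $G$ *$p$-common* if it lies on both $P_p$ and $P'_p$. Put a $p$-common edge $c$ into $C_p$ if every $p$-common edge that precedes $c$ on $P_p$ also precedes it on $P'_p$. The two paths order $C_p$ in the same way, and we use this order.

Fix $(u,F)$. With probability $2^{-O(k^4\log k)}/k!$, both calls succeed and $P_p$ and $P'_p$ contain the same edge $e_p\in F$ for every $p$. In this case, all vertices of $P_p$ before $e_p$ are alive under $F$, and all vertices of $P'_p$ after $e_p$ lie in $X(u,F)$. Hence no edge precedes $e_p$ on $P_p$ and follows it on $P'_p$, which gives $e_p\in C_p$. Earlier edges of $C_p$ precede $e_p$ on $P_p$, and later ones follow it on $P'_p$. So the system fits. ∎

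### 3.2 Anti-isolation for tight cones

**Definition 8 (Isolated family).** An *isolated family at $u$* of size $N$ consists of $k$-cuts $(u,F_1),\dots,(u,F_N)$ and vertices $v_1,\dots,v_N$ such that $v_j\in Y(u,F_i)$ if and only if $i=j$.

Proposition 3 does not bound $N$, because $v_j$ may lie in the cone of $(u,F_i)$ without lying in its tight cone.

**Lemma 9.** *There is an integer $\gamma=2^{O(f^4\log f)}$ such that every isolated family has size less than $\gamma$.*

*Proof.* By Lemma 7, some chain system fits at least $\rho N$ of the cuts. Keep only these. Write $G_i=G-F_i$, $X_i=X(u,F_i)$ and $Y_i=Y(u,F_i)$. Let $e_i^p$ be the edge of $F_i$ in $C_p$, and let $x_i^p$ be its position.

For each $i$, fix a path $R_i$ from $v_i$ to $u$ in $G_i$. If $R_i$ contains a chain edge, let the first one have position $y_i$ in chain $C_{p(i)}$. Otherwise let $p(i)=1$ and $y_i=\infty$. By Observation 6, $y_i>x_i^{p(i)}$. Keep a $1/k$ fraction of the indices with the same $p(i)$, and rename this chain $C_1$. The part of $R_i$ before its first chain edge avoids every $F_j$. Therefore
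$$x_j^1<y_i\quad\Longrightarrow\quad v_i\in X_j.\tag{1}$$

**Claim 10.** *No point lies in more than $2^k$ of the intervals $[x_i^1,y_i)$.*

*Proof.* Let $S$ be a set of indices whose intervals share a point, and let $Z=\bigcap_{j\in S}X_j$. By (1), $v_i\in Z$ for all $i\in S$. An edge entering $Z$ enters some $X_j$, so it equals some $e_j^p$. Its head lies in $X_i$ for all $i\in S$, so $x_j^p=\max_{i\in S}x_i^p$ by Observation 6. Thus at most $k$ edges enter $Z$. Also, $G[Z]$ contains no edge of $F_i$ for $i\in S$, since the tails of these edges lie outside $X_i$.

Let the *type* of $v_i$ be the set of edges entering $Z$ whose heads reach $v_i$ in $G[Z]$. Suppose that $v_i$ and $v_j$ have the same type, with $i\ne j$. For $e\in F_i$, consider the walk formed by $e$ and a path from its head to $v_i$ in $G_i$. This walk starts outside $Z$. After the last edge by which it enters $Z$, we can redirect it to $v_j$ inside $G[Z]$. So the head of every $e\in F_i$ reaches $v_j$ in $G_i$. This gives $v_j\in Y_i$, a contradiction. Hence $|S|\le2^k$. ◁

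By Claim 10, the intervals can be split into $2^k$ classes of pairwise disjoint intervals. Let $P$ be the index set of a largest class, so that $|P|\ge\rho N/(k2^k)$. Number it so that
$$i<j\quad\Longrightarrow\quad x_i^1<y_i\le x_j^1.\tag{2}$$

**Choosing landmarks.** Say that $l$ *$(p,q)$-crosses* $i$ if $x_l^p>x_i^p$ and $x_l^q<x_i^q$. Let $\tau=(k^6+1)^k$ and $\delta=1/(4k^2\tau)$. Repeat the following step as long as possible. Find a pair $(p,q)$ that has no landmark yet, and an index $l\in P$ that $(p,q)$-crosses at least $\delta|P|$ members of $P$. Make $l$ the *landmark* of $(p,q)$, and replace $P$ by those members.

There are at most $k^2$ steps. We show that $|P|\le2\tau$ at the end. This gives $N\le2\tau k2^k\delta^{-k^2}/\rho=2^{O(f^4\log f)}$, as required.

Suppose that $|P|>2\tau$. Join two members of $P$ if one $(p,q)$-crosses the other for some pair $(p,q)$ without a landmark. The resulting graph has average degree at most $2k^2\delta|P|=|P|/(2\tau)$. By Turán's theorem, it has an independent set $P'$ with $|P'|>\tau$. Whenever one member of $P'$ $(p,q)$-crosses another, the pair $(p,q)$ has a landmark, and this landmark $(p,q)$-crosses all of $P'$.

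Call an edge *marked* if it belongs to $F_l$ for a landmark $l$. There are at most $k^3$ marked edges. For $j\in P'$ and $p\in[k]$, fix a path $Q_j^p$ in $G_j$ from the head of $e_j^p$ to $v_j$. Record its first and last marked edges, or the fact that it has none. Since $|P'|>\tau$, there are $i<j$ in $P'$ for which these data agree for every $p$.

**Claim 11.** *$v_i$ reaches $v_j$ in $G_i$.*

*Proof.* By (2), $R_i$ contains an edge of $C_1$ whose tail is alive under $F_j$. As $u$ is dead under $F_j$, the path $R_i$ contains some edge $e_j^p$. Its tail lies in $X_i$, so $x_j^p>x_i^p$. Let $Q=Q_j^p$. If $Q$ avoids $F_i$, we are done.

Otherwise, let $e_i^q$ and $e_i^{q'}$ be the first and last edges of $F_i$ on $Q$. Their tails lie in $X_j$, so $x_i^q>x_j^q$ and $x_i^{q'}>x_j^{q'}$. Thus $j$ $(p,q)$-crosses $i$, and by (2), $i$ $(q',1)$-crosses $j$. Let $l$ and $l'$ be the landmarks of $(p,q)$ and $(q',1)$.

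- Since $x_l^p>x_j^p$, the first vertex of $Q$ is alive under $F_l$. Since $x_l^q<x_i^q$, the tail of $e_i^q$ is dead under $F_l$. So $Q$ has a marked edge before $e_i^q$.
- Since $x_{l'}^{q'}>x_i^{q'}$, the head of $e_i^{q'}$ is alive under $F_{l'}$. Since $x_{l'}^1<x_j^1<y_j$, the vertex $v_j$ is dead under $F_{l'}$ by (1). So $Q$ has a marked edge after $e_i^{q'}$.

Hence all edges of $F_i$ on $Q$ lie between its first and last marked edges. Replace this part of $Q$ by the part of $Q_i^p$ between the same two edges. The result is a walk in $G_i$ from the head of $e_j^p$ to $v_j$, and $v_i$ reaches its start along $R_i$. ◁

By (1) and (2), $v_j\in X_i$. Since $v_i\in Y_i$, Claim 11 and Observation 2 give $v_j\in Y_i$, a contradiction. ∎

It follows that the small tight cones of a vertex have a small union, with respect to any measure.

**Corollary 12.** *Let $\mu$ be a probability distribution on $V(G)$, let $h$ be a vertex, and let $\varepsilon>0$. Let $U$ be the union of the tight cones of measure at most $\varepsilon$, over all $k$-cuts $(h,F)$. Then $\mu(U)\le\gamma^2\varepsilon$.*

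*Proof.* For each $v\in U$, fix one such tight cone $Y_v$ containing $v$. Suppose that $\mu(U)>\gamma^2\varepsilon$. Draw $v_1,\dots,v_\gamma$ independently from $\mu$ conditioned on $U$. For $i\ne j$, the probability that $v_j\in Y_{v_i}$ is less than $\gamma^{-2}$. So some outcome is an isolated family of size $\gamma$, contradicting Lemma 9. ∎

## 4 Labels for Single-Source Reachability

In this section we prove the upper bound of Theorem 1.

**Theorem 13.** *Single-source reachability under $f\ge2$ edge failures has a labeling scheme with error $1/3$ and length $2^{O(f^5\log f)}\lambda_f(n)$. It also has an exact scheme of length $2^{O(f^5\log f)}\lambda_f(n)\log n$. For fixed $f$, encoding takes expected time $n^{O(f)}$ and decoding takes polylogarithmic time.*

### 4.1 Certifying a cut

**Definition 14 (Charts and records).** A *chart* is a chain system $(C_1,\dots,C_k)$ together with a set $I\subseteq[k]$. The chains indexed by $I$ are *stored*, and the others are *hidden*. For $S\subseteq V(G)$, let $B(S)$ be the set of vertices that reach $S$ without using a chain edge. The *summary* of $S$ consists of:

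- a bit saying whether $s\in B(S)$;
- for each $p\in I$, the least position $m_p$ of an edge of $C_p$ with head in $B(S)$, or $\infty$ if there is none;
- a list of at most $2^f$ vertices representing the set of those heads of hidden-chain edges that lie in $B(S)$.

The *record* of a vertex $u$ consists of $I$ and the summary of $\{u\}$. The record of the edge at position $x$ of a stored chain $C_p$ consists of $p$, $x$, and the summary of the set of tails of all later edges of $C_p$.

**Definition 15 (Certification).** Let $|F|=k$. A chart *certifies* $(u,F)$ if we can choose an edge $e_p\in F$ in each stored chain $C_p$, say at position $x_p$, so that each summary in the records of $u$ and of the edges $e_p$ satisfies:

1. its bit says that $s\notin B(S)$;
2. $m_p\ge x_p$ for all $p\in I$;
3. each listed vertex is dead under $F\setminus\{e\}$ for some $e\in F$.

**Lemma 16.** *If a chart certifies $(u,F)$, then $u$ is dead under $F$.*

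*Proof.* Let $B$ be the union of the sets $B(S)$ over the summaries involved. Then $u\in B$ and $s\notin B$. A path from $s$ to $u$ in $G-F$ would enter $B$ by some edge $c$, and $c$ must be a chain edge.

Suppose $c$ lies in a stored chain $C_p$. By condition 2 and since $c\notin F$, it comes after $e_p$. Then its tail is in $B$, which is impossible.

So $c$ lies in a hidden chain. Its head is alive under $F$ and belongs to one of the represented sets. Hence some listed vertex is alive under $F$, contradicting condition 3. ∎

**Lemma 17.** *Given a vertex $h$ and a set $U\subseteq V(G)$, we can sample a chart in which all edges of stored chains have their heads in $U$, with the following property. For each $k$-cut $(h,F)$ with $Y(h,F)\subseteq U$, with probability at least $\rho2^{-k}$ the chart certifies $(u,F)$ for every $u$ that is dead under $F$.*

*Proof.* Sample a chain system for $h$ by Lemma 7, and choose $I\subseteq[k]$ uniformly. Delete from the stored chains all edges with head outside $U$. Delete from the hidden chains all edges with head in $U$. With probability at least $\rho2^{-k}$, the sampled system fits $(h,F)$ and no edge of $F$ is deleted. Then the final system also fits.

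Assume this, and let $u$ be dead under $F$. The tails of chain edges that come after an edge of $F$ are dead too. As $F$ consists of chain edges, every set $B(S)$ in Definition 15 contains only dead vertices. This gives condition 1, and Observation 6 gives condition 2.

A listed vertex is a dead head of an edge in a hidden chain. By Observation 6, this edge belongs to $F$ or comes after an edge of $F$. So the vertex lies in $X(h,F)\setminus U\subseteq X(h,F)\setminus Y(h,F)$. Observation 2 now gives condition 3. ∎

### 4.2 Distributing the records

A *round* consists of a set of charts and a choice, for each vertex and edge, of the records it *holds*. A round *serves* a $k$-cut if one of its charts certifies the cut using only records that are held.

Fix an integer $\beta$ with $2\le\beta\le n$, and put $L=\lfloor\log_\beta(2n)\rfloor+1$ and $\sigma=\rho2^{-f}/6$. A round is *light* if it has at most $nL$ charts, every vertex holds at most $\gamma L$ records, and every edge holds at most $8k\gamma^2\beta L$ records. Thus increasing $\beta$ moves load from the vertices to the edges.

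**Lemma 18.** *For every distribution $\pi$ on the $k$-cuts, some light round serves a set of $k$-cuts of $\pi$-measure at least $\sigma$.*

*Proof.* Define a distribution $\mu$ on the vertices as follows. With probability $1/2$, take a uniform vertex. Otherwise, draw $(u,F)$ from $\pi$ and take the head of a uniform edge of $F$. Every tight cone has measure at least $1/(2n)$. So every $k$-cut has a *scale* $j\in\{0,\dots,L-1\}$, defined by
$$\beta^{-j-1}<\mu(Y(u,F))\le\beta^{-j}.$$

**Charts.** For each $j$, draw $\beta^{j+1}$ vertices independently from $\mu$, and let $H_j$ be the resulting set of *hubs*. For $h\in H_j$, let $U_j(h)$ be the set given by Corollary 12 for $\varepsilon=\beta^{-j}$. Sample a chart for $h$ and $U_j(h)$ by Lemma 17, with fresh randomness.

**Records of vertices.** For a vertex $u$ and a scale $j$, consider the tight cones that meet $H_j$, among those of the $k$-cuts $(u,F)$ of scale $j$. Let $H_j(u)\subseteq H_j$ be a minimal set meeting all of them, chosen without looking at the charts. By minimality, each member of $H_j(u)$ is the only member in one of these tight cones. So $|H_j(u)|<\gamma$ by Lemma 9. The vertex $u$ holds its records for the charts of the hubs in $H_j(u)$, for all $j$.

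**Records of edges.** Let $\mathrm{load}(v)$ be the number of pairs $(j,h)$ with $h\in H_j$ and $v\in U_j(h)$. An edge holds all of its records if its head has load at most $8k\gamma^2\beta L$, and none otherwise. An edge lies in a stored chain only when its head is in the corresponding set $U_j(h)$. Hence the round is light.

**Analysis.** Draw $(u,F)$ from $\pi$, and let $j$ be its scale. For every choice of hubs, Corollary 12 gives $\sum_v\mu(v)\,\mathrm{load}(v)\le\gamma^2\beta L$. By the definition of $\mu$, the heads of $F$ have expected total load at most $2k\gamma^2\beta L$. So with probability at least $3/4$, every edge of $F$ holds all of its records.

The set $H_j$ misses $Y(u,F)$ with probability at most $(1-\beta^{-j-1})^{\beta^{j+1}}<0.37$. Hence, with probability more than $1/3$, the edges of $F$ hold all their records and there is a hub $h\in H_j(u)\cap Y(u,F)$.

In that case $(h,F)$ is a $k$-cut and $Y(h,F)\subseteq Y(u,F)$, so $Y(h,F)\subseteq U_j(h)$. By Lemma 17, the chart of $h$ certifies $(u,F)$ with probability at least $\rho2^{-k}$. The expected measure served is therefore at least $2\sigma$. In particular, the measure served is at least $\sigma$ with probability at least $\sigma$. ∎

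We remove the dependence on $\pi$ by iterative reweighting, as in [8].

**Corollary 19.** *There is a distribution on light rounds that serves each $k$-cut with probability at least $\sigma/4$.*

*Proof.* Let $N$ be the number of $k$-cuts, which we may assume is positive. We build $R=\lceil(4/\sigma)\ln(2N)\rceil$ rounds. A cut that has been served $c$ times so far has weight $2^{-c}$, and the next round comes from Lemma 18 applied to the normalized weights. Each round multiplies the total weight by at most $1-\sigma/2$. At the end, every cut satisfies $2^{-c}\le N\exp(-\sigma R/2)\le\exp(-\sigma R/4)$, so $c\ge\sigma R/4$. Take one of the $R$ rounds uniformly. ∎

### 4.3 A recursive labeling scheme

We define vertex labels $\mathrm{lab}_k(u)$ for $k=1,\dots,f$. The final label of $u$ is $\mathrm{lab}_f(u)$. The label of an edge is everything it receives at the $f$ levels.

**Level 1.** Subdivide all edges and compute the dominator tree from $s$. A vertex $u$ is dead under $\{e\}$ exactly when it is unreachable in $G$ or the subdivision vertex of $e$ is its ancestor. So a reachability bit and a preorder interval, $O(\log n)$ bits in all, answer every query with $|F|\le1$.

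**Level $k\ge2$.** Use $\beta=\lceil\log n\rceil$ if $k<f$, and $\beta=2$ if $k=f$. Let $\eta=4^{-f^2-1}$. Draw $\lceil(4/\sigma)\ln(1/\eta)\rceil$ rounds from Corollary 19, independently of each other and of the other levels. Each vertex and edge receives the records it holds, tagged with an identifier of the round and chart. In these records, every listed vertex $w$ is replaced by $\mathrm{lab}_{k-1}(w)$. The label $\mathrm{lab}_k(u)$ consists of $\mathrm{lab}_{k-1}(u)$ and the records that $u$ receives.

The decoder $\mathtt{Dead}(u,F)$, for $|F|=k$, reads $\mathrm{lab}_k(u)$ and the labels of $F$.

- **Step 1: Base case.** If $k\le1$, answer from level 1.
- **Step 2: Smaller cuts.** If $\mathtt{Dead}(u,F\setminus\{e\})$ returns yes for some $e\in F$, return yes.
- **Step 3: Charts.** For each level-$k$ record of $u$, test Definition 15 for its chart, using the records of the edges of $F$. Test condition 3 by calling $\mathtt{Dead}(w,F\setminus\{e\})$ for all listed $w$ and all $e\in F$. Return yes if some chart passes, and no otherwise.

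*Proof of Theorem 13.*

**Correctness.** By induction on $k$ and Lemma 16, the answer yes is always correct. Let $\varepsilon_k$ be the largest probability of the answer no, over all $(u,F)$ with $|F|=k$ and $u$ dead. Then $\varepsilon_1=0$.

If $F$ is not a minimal $(s,u)$-cut, Step 2 fails with probability at most $\varepsilon_{k-1}$. Otherwise, with probability at least $1-\eta$, some sampled round serves $(u,F)$. Fix a chart that witnesses this. It passes as soon as at most $(k+1)2^f\le4^f$ particular calls on dead vertices return yes. These calls are determined by level $k$, which is independent of the lower levels. Hence $\varepsilon_k\le\eta+4^f\varepsilon_{k-1}$, and so $\varepsilon_k\le4^{f^2}\eta<1/3$ for all $k\le f$.

**Length analysis.** Let $\ell_k\ge\log n$ bound the length of $\mathrm{lab}_k$, and let $g=2^{O(f^4\log f)}$ be large enough. A record at level $k$ takes $2^{O(f)}\ell_{k-1}$ bits. Since the rounds are light, we can take $\ell_k=gL\ell_{k-1}$, and an edge receives at most $\beta\ell_k$ bits at level $k$.

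For $k<f$ we have $L=O(\log n/\log\log n)$, so
$$\ell_{f-1}\le 2^{O(f^5\log f)}\,\log n\,(\log n/\log\log n)^{f-2}.$$
At each of these levels an edge receives $O(\ell_{f-1}\log n)$ bits. At level $f$ we have $\beta=2$ and $L=O(\log n)$, so vertices and edges receive $O(g\,\ell_{f-1}\log n)$ bits. The total is $2^{O(f^5\log f)}\lambda_f(n)$.

**Exact labels.** Concatenate $O(f\log n)$ independent labelings, and report that $u$ is dead if any of them does. There are $n^{O(f)}$ queries, so with probability at least $1/2$ all are answered correctly. The encoder checks this and retries if necessary.

**Time analysis.** Tight cones, representative sets, hitting sets and served cuts can all be computed by enumerating the $n^{O(f)}$ queries. Each use of Lemma 18 takes at most $1/\sigma$ attempts in expectation. The decoder has recursion depth at most $f$ and makes $O_f(\log n)$ calls at each node. ∎

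## 5 Strong Connectivity

In this section a query consists of vertices $u,v$ and a set $F$ of at most $f$ edges. It asks whether $u$ and $v$ lie in the same strong component of $G-F$. We reduce this to Theorem 13. The balanced separators and the case distinction below follow Hoppenworth, Saranurak and Wang [13], who used them for sparse subgraphs. We give a full proof of the form we need.

**Lemma 20.** *In time $n^{O(f)}$ we can compute a family of pairs $(r,W)$ with $r\in W\subseteq V(G)$ such that:*

- *each vertex lies in $W$ for $O(f2^f\log n)$ pairs;*
- *if $|F|\le f$ and $K$ is a strong component of $G-F$, then $r\in K\subseteq W$ for some pair.*

*Proof.* We process vertex sets $Q$ recursively, starting from $V(G)$. For $v\in Q$ and $|F|\le f$, let $X^-(v,F)$ be the set of vertices that reach $v$ in $G[Q]-F$, and let $X^+(v,F)$ be the set reached from $v$ there. Call $T\subseteq Q$ *balanced* if all strong components of $G[Q]-T$ have at most $|Q|/2$ vertices.

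Start with $T=Q$. Suppose that some set $X=X^\pm(v,F)$ and its complement in $Q$ both contain more than $f$ vertices of $T$. In one of the two directions, at most $f$ edges join $X$ and $Q\setminus X$. Remove from $T$ all its vertices on the smaller side, and add the heads of these edges. Every strong component now lies within one side, and those on the larger side avoid the old $T$. So the new set is balanced and smaller. We repeat until no such $X$ exists.

We then output two kinds of pairs.

- Fix $\min(|T|,2f+1)$ vertices of $T$, and output $(r,Q)$ for each such vertex $r$.
- For $r\in T$ and each sign, let $W_r^\pm$ be the set of $v\in Q$ for which some $F$ satisfies $r\in X^\pm(v,F)$ and $|X^\pm(v,F)\cap T|\le f$. Output $(r,W_r^\pm)$ if $r\in W_r^\pm$.

Finally, we recurse on the strong components of $G[Q]-T$. The recursion has depth $O(\log n)$.

For the first property, fix $v$ and a sign. For each $r$ with $v\in W_r^\pm$, choose a witness $F_r$. Join distinct such $r,r'$ if $r'\in X^\pm(v,F_r)$. This graph has average degree at most $2f-2$, so it has an independent set containing a $1/(2f-1)$ fraction of its vertices. By Proposition 3, applied to $G[Q]$ or its reverse, that set has size at most $2^f$. So $v$ is in $O(f2^f)$ pairs at each depth.

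For the second property, let $Q$ be the deepest processed set containing $K$. Then $K$ contains some $r\in T$. The sets $X^-(v,F)$ and $X^+(v,F)$ are the same for all $v\in K$, and their intersection is $K$. If one of them contains at most $f$ vertices of $T$, then $K\subseteq W_r^\pm$ for that sign. Otherwise each misses at most $f$ vertices of $T$. Then $K$ misses at most $2f$ of them, and so contains one of the fixed vertices. ∎

For each pair $(r,W)$, build the exact labels of Theorem 13 for $G[W]$ and for its reverse, with source $r$. Give each vertex and edge its labels from all pairs that contain it, tagged by the pair. By Lemma 20, $u$ and $v$ are strongly connected in $G-F$ exactly when, for some pair containing both, each of them reaches $r$ and is reached from $r$ in $G[W]-F$. This proves the following.

**Theorem 21.** *Strong connectivity under $f\ge2$ failures has an exact labeling scheme of length $2^{O(f^5\log f)}\lambda_f(n)\log^2n$.*

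## 6 Lower Bound

In this section we complete the proof of Theorem 1. The last step is an entropy version of the doubling argument of Gavoille, Peleg, Pérennes and Raz [12], also used in [14]. For $f=2$, our bound is essentially an application of that argument. The nested gadgets that give a further factor for each additional failure are new. Their analysis in Claim 25 uses a counting idea from simultaneous-message protocols [3].

**Theorem 22.** *For fixed $f\ge2$, every labeling scheme with error $1/3$ for single-source reachability under $f$ vertex failures has length $\Omega_f(\lambda_f(n))$, even on acyclic graphs. The same bound holds for strong connectivity in general directed graphs.*

*Proof.* Let $\ell$ be the label length. We may assume that $\ell\le\log^fn$. Set
$$d=f-2,\qquad b=\lfloor\tfrac18\log n\rfloor,\qquad M=2^b,\qquad D=\lceil\log^{2f}n\rceil,\qquad m=\Big\lfloor\frac{\log n}{8\log D}\Big\rfloor.$$

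**Patterns.** A *pattern* is a strictly decreasing sequence $K=(j_1,\dots,j_i)$ over $[m]$ with $0\le i\le d$. It is *full* if $i=d$. There are $\binom md$ full patterns, and $R\le\log^dn$ patterns in all.

Put $j_0=m+1$. The *parent* of a nonempty pattern is obtained by dropping $j_i$ if $j_i=j_{i-1}-1$, and by increasing $j_i$ by one otherwise. This defines a tree rooted at the empty pattern $\varnothing$. Let
$$S(\varnothing)=[m],\qquad S(j_1,\dots,j_i)=[j_i]\cup\{j_1,\dots,j_i\}.$$
The set of a pattern is contained in the set of its parent.

Let $J=(j_1,\dots,j_d)$ be full. A pattern $K$ *precedes* $J$ if, for some $i$, it starts with $j_1,\dots,j_{i-1}$ and its $i$th entry is smaller than $j_i$. On full patterns this is the lexicographic order. The *guards* of $J$ are the patterns $(j_1,\dots,j_{i-1},j_i-1)$ for those $i\in[d]$ with $j_i\ge2$. They all precede $J$.

**Claim 23.** *If $K$ precedes $J$, then $S(J)\not\subseteq S(K)$. The path from a full pattern $J'$ to the root contains a guard of $J$ if and only if $J'$ precedes $J$.*

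*Proof.* If $K$ first differs from $J$ in entry $i$, then $j_i\in S(J)\setminus S(K)$. The nonempty patterns on the path from $J'$ to the root are those of the form $(j'_1,\dots,j'_{i-1},j)$ with $j'_i\le j<j'_{i-1}$. The $i$th guard is among them exactly when $J'$ agrees with $J$ before entry $i$ and $j'_i<j_i$. ◁

**Addresses.** Take a set $T$ of $2\lceil\log b\rceil$ new coordinates, and distinct subsets $T_0,\dots,T_{b-1}\subseteq T$ of size $|T|/2$. An *address* $z$ assigns a number in $[M^2]$ to coordinate $0$, and a number in $[D]$ to each coordinate in $[m]\cup T$. Define
$$\mathrm{supp}(t,K)=\{0\}\cup T_t\cup S(K).$$

**The graph.** The graph has three parts.

- *Gadgets.* For each binary string $\nu$ with $|\nu|<b$, each pattern $K$ and each address $z$, there is a vertex $g(\nu,K,z)$. Two addresses name the same vertex exactly when they agree on $\mathrm{supp}(|\nu|,K)$. If $K'$ is the parent of $K$, there is an edge from $g(\nu,K,z)$ to $g(\nu,K',z)$.
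- *Query paths.* For each address $z$, there is a path $P_z$ on vertices $q(\omega,z)$, one for each binary string $\omega$ with $|\omega|\le b$. They appear in the in-order of the binary tree: the strings starting with $\nu0$, then $\nu$, then the strings starting with $\nu1$. For $|\nu|<b$, there is an edge from $g(\nu,\varnothing,z)$ to $q(\nu,z)$.
- *The source path.* This path starts at $s$ and visits vertices $p(t,J,y)$ in lexicographic order, where $0\le t<b$, $J$ is full, and $0\le y<M$. Each vertex $g(\nu,J,z)$ with $J$ full has a *value* $x\in\{0,\dots,M-1\}$ and receives an edge from $p(|\nu|,J,x)$.

The graph is acyclic. There are $M^2D^{m+|T|}\le n^{3/8+o(1)}$ addresses, and hence at most $n^{1/2+o(1)}$ vertices. We pad it to $n$ vertices.

**Claim 24.** *Let $|\nu|=t<b$ and $|w|=b-t-1$. Delete $q(\nu0w,z)$, $p(t,J,y)$, and $g(\nu,K,z)$ for each guard $K$ of $J$. These are at most $f$ vertices. Then $s$ reaches $q(\nu1w,z)$ if and only if the value of $g(\nu,J,z)$ is less than $y$.*

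*Proof.* Supports only grow towards the root of the pattern tree. So a path to the target must leave the source path at some $p(|\nu'|,J',x)$, climb from $g(\nu',J',z)$ to $g(\nu',\varnothing,z)$, and then follow $P_z$.

It must enter $P_z$ between $q(\nu0w,z)$ and the target, so $\nu'=\nu$ or $|\nu'|>t$. The deletion on the source path excludes $|\nu'|>t$. For $\nu'=\nu$, it also excludes every $J'$ after $J$. By Claim 23, the guards exclude every $J'$ before $J$ and do not block $J$ itself. The one remaining route survives exactly when $x<y$. ◁

Now choose all values independently and uniformly, and run the encoder. The labels become random variables, and $H$ denotes Shannon entropy. For an address $z$, define the following.

- $\mathbf x_{t,J}(z)$ is the tuple of the $2^t$ values of the vertices $g(\nu,J,z)$ with $|\nu|=t$.
- $W_t(z)$ consists of all labels on the source path, and the labels and values of all $g(\nu,K,z)$ with $|\nu|<t$.
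- $W_{t,J}(z)$ consists of $W_t(z)$, and the labels and values of all $g(\nu,K,z)$ with $|\nu|=t$ and $K$ preceding $J$.
- $\Lambda_w(z)$ is the tuple of labels of all $q(\omega,z)$ such that $|\omega|=b$ and $\omega$ ends with $w$.

**Claim 25.** *For all $t$ and $J$, the average over $z$ of $H(\mathbf x_{t,J}(z)\mid W_{t,J}(z))$ is at least $2^t(b-1)$.*

*Proof.* Fix the coordinates outside $\mathrm{supp}(t,J)$, and let $Z$ be the set of addresses with these coordinates. Then $|Z|\ge M^2$. The tuples $\mathbf x_{t,J}(z)$ for $z\in Z$ involve distinct vertices, so their joint entropy is $2^tb|Z|$.

Fewer than $2^{t+1}R$ pairs $(\nu,K)$ contribute to $W_{t,J}$. The support of each of them misses a nonzero coordinate of $\mathrm{supp}(t,J)$. Indeed, if $|\nu|<t$ it misses one in $T_t$, and otherwise Claim 23 applies. So each pair gives at most $|Z|/D$ distinct vertices as $z$ ranges over $Z$. Hence all the variables $W_{t,J}(z)$ with $z\in Z$ are together described by at most
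$$(bRM+1)\ell+2^{t+1}R(\ell+b)\,|Z|/D\ \le\ 2^t|Z|$$
bits, for large $n$. Conditioned on all of them, the tuples still have joint entropy at least $2^t(b-1)|Z|$. The claim follows, since entropy is subadditive and does not decrease when conditions are dropped. ◁

**Claim 26.** *If $|w|=b-t-1$, then $H(\mathbf x_{t,J}(z)\mid W_{t,J}(z),\Lambda_w(z))\le0.92\cdot2^tb$.*

*Proof.* Reveal each value $x$ one bit at a time, starting with the most significant. Let $y$ consist of the bits revealed so far, then a one, then zeros. The next bit is zero exactly when $x<y$. Claim 24 gives a query for this event, and all of its labels occur in $W_{t,J}(z)$ and $\Lambda_w(z)$. The query is determined by the graph, so the decoder errs on it with probability at most $1/3$. By Fano's inequality, the conditional entropy of the bit is at most the binary entropy of $1/3$, which is below $0.92$. Sum over the $2^tb$ bits. ◁

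Fix $t$ and a string $w$ of length $b-t-1$. By Claims 25 and 26, the mutual information $I(\Lambda_w;\mathbf x_{t,J}\mid W_{t,J})$ is at least $2^t(0.08b-1)$ on average over $z$. List the full patterns in order as $J_1,J_2,\dots$. In the sequence
$$W_t,\quad W_{t,J_1},\quad (W_{t,J_1},\mathbf x_{t,J_1}),\quad W_{t,J_2},\quad (W_{t,J_2},\mathbf x_{t,J_2}),\quad\dots,\quad W_{t+1},$$
each term determines the previous one. Telescoping gives, on average over $z$,
$$H(\Lambda_w\mid W_{t+1})\le H(\Lambda_w\mid W_t)-\binom md\,2^t(0.08b-1).\tag{3}$$

For $0\le t\le b$, let $\varphi_t$ be $2^{-t}$ times the average of $H(\Lambda_w(z)\mid W_t(z))$ over all $z$ and all $w$ of length $b-t$. Then $\varphi_0\le\ell$ and $\varphi_b\ge0$. Since $\Lambda_w$ consists of $\Lambda_{0w}$ and $\Lambda_{1w}$, subadditivity and (3) give
$$\varphi_{t+1}\le\varphi_t-\tfrac12\binom md(0.08b-1).$$
Summing over $t$, we obtain
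$$\ell\ \ge\ \frac b2\binom m{f-2}(0.08b-1)\ =\ \Omega_f\!\left(\log^2n\,\Big(\frac{\log n}{\log\log n}\Big)^{f-2}\right).$$

For strong connectivity, add an edge from every other vertex to $s$. A surviving vertex is then strongly connected to $s$ exactly when $s$ reaches it. The label of $s$ is already part of $W_0$, so the same proof applies. ∎

## 7 Conclusion

We determined the bounded-error label length of single-source reachability under any fixed number of failures, and obtained polylogarithmic exact labels for reachability and strong connectivity. Several questions remain. We do not know whether exact labels need the extra factor of $\log n$, or whether strong connectivity is harder than reachability. Our encoder takes time $n^{O(f)}$, and a fixed-parameter encoder would be desirable. It would also be interesting to reduce the factor $2^{O(f^5\log f)}$ to $2^{O(f)}$.
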